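\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pc}{\preccurlyeq}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{An asymptotic formula for primes of the form $X^2+(Y^2+1)^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured asymptotic formula for the number of primes $a^2+(b^2+1)^2\leq X$, whose order of magnitude was found by Merikoski. The result holds for $a^2+f(b)^2$ whenever $f$ is a quadratic polynomial with non-zero discriminant, and the error term saves any power of $\log X$. It remains true if $b$ is confined to an interval of length $X^{5/21+\eta}$, which gives a thinner sequence than the $a^2+b^4$ of Friedlander and Iwaniec. We obtain Type II information in the whole range allowed by the diagonal. The main new step is an amplification over sublattices of $\Z^2$ which lowers the moduli produced by Cauchy--Schwarz. The resulting mean square is estimated by correlations of Kloosterman sums.
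\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fouvry and Iwaniec \cite{fouvryi} counted primes $a^2+n^2$ with $n$ in any set whose density is at least a negative power of the logarithm. Friedlander and Iwaniec \cite{FI} then obtained an asymptotic formula with $n$ a square, a sequence with only about $X^{3/4}$ members up to $X$. Their theorem was extended to squares of primes by Heath-Brown and Li \cite{hbli} and to other binary quadratic forms by Xiao \cite{xiao}. These three works depend on the multiplicative structure of the squares.

Merikoski \cite{M1} treated $n=b^2+1$, where this structure is absent. He proved Type II estimates for $X^{1/4+\eta}\ll N\ll X^{1/3-\eta}$. That range is too short for an asymptotic formula, but by Harman's sieve he showed that the number of primes $a^2+(b^2+1)^2\leq X$ has order $X^{3/4}/\log X$, with a lower bound of $0.6$ times the expected value. His later asymptotic formula for general sets \cite{M2} needs at least $X^{2/5+\eps}$ values of $n$, while here there are $X^{1/4}$. We prove the expected asymptotic formula. Let $\chi$ be the non-principal character modulo $4$, and put
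\[
\kappa:=\int_0^1\sqrt{1-t^4}\,dt .
\]
Euler products are taken over the primes in increasing order.

\begin{theorem}\label{thm1}
The number of primes $p\leq X$ of the form $a^2+(b^2+1)^2$ is
\[
(1+o(1))\,\kappa\prod_{p>2}\bigg(1-\frac{\chi(p)}{p}+\frac{1}{p(p-1)}\bigg)\frac{X^{3/4}}{\log X}.
\]
\end{theorem}

More generally, fix
\[
f(t)=At^2+A_1t+A_0\in\Z[t],\qquad A\geq1,\qquad D:=A_1^2-4AA_0\neq0 .
\]
Let $\rho(r)$ be the number of roots of $f$ modulo $r$, and define the positive constant
\[
\mathfrak S_f:=\prod_p\bigg(1-\frac{\chi(p)(p-\rho(p))}{p(p-1)}\bigg).
\]

\begin{theorem}\label{thm2}
For every $C>0$ we have
\[
\sum_{\substack{a,b\geq1\\ a^2+f(b)^2\leq X}}\Lambda(a^2+f(b)^2)=\frac{\kappa\,\mathfrak S_f}{\sqrt A}X^{3/4}+O_{f,C}\bigg(\frac{X^{3/4}}{\log^CX}\bigg).
\]
\end{theorem}

The method also works with fewer than $X^{1/4}$ values of $b$.

\begin{theorem}\label{thm3}
Let $\eta,C>0$. Let $\I\subset(0,\infty)$ be an interval of length $L\geq X^{5/21+\eta}$ with $f(\I)\subseteq[\eta X^{1/2},(1-\eta)X^{1/2}]$. Then
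\[
\sum_{\substack{a\geq1,\ b\in\I\\ a^2+f(b)^2\leq X}}\Lambda(a^2+f(b)^2)=\mathfrak S_f\int_\I\sqrt{X-f(t)^2}\,dt+O_{f,\eta,C}\bigg(\frac{LX^{1/2}}{\log^CX}\bigg).
\]
\end{theorem}

\begin{remark}
The hypothesis $D\neq0$ is essential in Section \ref{weilsection}, so we do not obtain a new proof for $a^2+b^4$. We also do not reach cubic $f$. The amplification (Proposition \ref{ampprop}) applies to any sequence, but even with an optimal mean square estimate it would give the whole Type II range only for sets of more than $X^{1/5}$ values of $n$. A cubic has about $X^{1/6}$.
\end{remark}

\subsection{Sketch of the arguments}

Consider Theorem \ref{thm2}. We subtract from the indicator function of the values of $f$ its major arc model and call the difference $\lambda^\flat$. A model of this kind is used for the squares by Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP}. The model is a dense sequence, to which the theorem of Fouvry and Iwaniec applies. By Vaughan's identity and factorization in $\Z[i]$, the main task is to find cancellation in
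\[
\sum_{|w|^2\sim M}\sum_{|z|^2\sim N}\alpha_w\beta_z\lambda^\flat(w\cdot z),\qquad MN=X,\quad N\leq X^{1/2},
\]
where $w,z\in\Z^2$. As in \cite{FI,M1}, Cauchy--Schwarz leads to the congruence
\[
f(b_2)\equiv\nu f(b_1)\ (q),\qquad b_1,b_2\ll X^{1/4},
\]
where $q=|\det(z_1,z_2)|\ll N$ and $z_2\equiv\nu z_1\ (q)$. In \cite{M1} the solutions are counted by the Weil bound, with an error of about $q^{1/2}$. This is smaller than the main term $X^{1/2}/q$ if $q<X^{1/3}$. We make two changes.

First, we estimate the error in mean square over $\nu$. Averaging over $q$ and $\nu$ is also exploited in \cite{hbli,M2}, by means of the large sieve. In our case the complete sums are Kloosterman sums evaluated at rational functions of $\nu$, and they are almost orthogonal by Deligne's theorem. This allows $q<X^{2/5}$.

Second, we lower the moduli. A primitive $z$ lies in exactly one lattice $g\Z^2$ of each prime index $p\sim P$, and $w\cdot gv=g^Tw\cdot v$. The bilinear form therefore breaks into about $P^2$ pieces, all of which are bilinear forms for one and the same matrix
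\[
\Theta=(\lambda^\flat(u\cdot v)),\qquad |u|^2\ll MP,\quad |v|^2\ll N/P .
\]
Using the operator norm of $\Theta$ for every piece would be wasteful. However, the variable $u$ lies in a different lattice $g^T\Z^2$ in each piece, so the coefficient vectors are almost orthogonal. As a result the off-diagonal part of $\Theta^T\Theta$ enters only through its Hilbert--Schmidt norm, with no loss in $P$. That norm is the mean square above, with $q\ll N/P$. The diagonal requires $P^2<NX^{-1/4}$. For $N=X^{1/2}$ we may thus take $P$ close to $X^{1/8}$, and the moduli drop to about $X^{3/8}<X^{2/5}$.

Amplification of bilinear forms goes back to Duke, Friedlander and Iwaniec \cite{DFI}, and Blomer and Pascadi \cite{BP} combine a different amplification with a fourth moment of eigenvalues for Kloosterman sums. We have not found Proposition \ref{ampprop} in the literature.

The model is defined in Section \ref{setupsection}, and the Type I sums are treated in Section \ref{typeisection}. Section \ref{typeiisection} contains the amplification, which reduces the Type II estimate to a mean square bound. Section \ref{weilsection} deals with complete sums, and the mean square bound is proved in Section \ref{energysection}. The theorems are deduced in Section \ref{finalsection}.

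\subsection{Notations}

We write $n\sim N$ for $N<n\leq2N$, $e(x)=e^{2\pi ix}$, $e_q(x)=e(x/q)$ and $x_+=\max\{x,0\}$. The divisor function is $\tau$, and $\ord\xi$ is the order of $\xi\in\QQ/\Z$. A star restricts a sum to reduced residue classes. Sequences carry the $\ell^2$ norm and matrices the operator norm, both written $\|\cdot\|$. We identify $\Z^2$ with $\Z[i]$, and call a vector primitive if its coordinates are coprime. Implied constants may depend on $f$, $\eta$, $\eps$, $C$ and the order of a derivative. Exponents written $O(1)$ are absolute. Throughout, $X$ is large.

\section{The set-up}\label{setupsection}

Fix $0<\eta\leq1/100$, and let $\eta_0>0$ be sufficiently small in terms of $\eta$. Put
\[
B:=X^{1/4},\qquad Y:=X^{1/2},
\]
and let $K,R$ be parameters with
\[
\log^2X\leq K\leq R\leq X^{\eta_0}.
\]
We write $U\pc V$ if $U\ll R^{O(1)}X^\eps V$ for every $\eps>0$. Since $\eta_0$ is small, a bound $U\pc X^{-\eta/300}V$ implies $U\ll V/R$.

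Let $\I\subseteq[B/K,2B]$ be an interval of length $L\geq X^{5/21+\eta}$. Choose a smooth $\psi:\R\to[0,1]$ which is supported on $\I$, equals $1$ on $\I$ except within $L/K$ of the endpoints, has total variation $2$, and satisfies $\psi^{(j)}\ll(K/L)^j$. On $\I$ we have $B/K\ll f'\ll B$. Define
\[
\lambda(n):=\sum_{b\in\Z:\,f(b)=n}\psi(b),\qquad \omega(f(t)):=\frac{\psi(t)}{f'(t)}\quad(t\in\I),
\]
with $\omega=0$ outside $f(\I)$. The interval $f(\I)$ has length $\ll LB$, and
\begin{equation}\label{omega}
\frac{Y}{K^2}\ll y\ll Y\quad(y\in f(\I)),\qquad \omega^{(j)}\ll\frac KB\bigg(\frac{K^2}{LB}\bigg)^j,\qquad\int\omega\leq L .
\end{equation}

For $\xi\in\QQ/\Z$ of order $d$ let
\[
G(\xi):=\frac1d\sum_{x\,(d)}e(\xi f(x)).
\]
By the usual bound for Gauss sums and by orthogonality,
\begin{equation}\label{gauss}
G(\xi)\ll(\ord\xi)^{-1/2},\qquad\sum_{r\xi=0}G(\xi)=\rho(r).
\end{equation}
Also $\rho(r)\ll\tau(r)$, since $4Af(x)=(2Ax+A_1)^2-D$ and $D\neq0$. We define
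\[
\lambda^\sharp(n):=\omega(n)\sum_{\ord\xi\leq R}G(\xi)e(-\xi n),\qquad\lambda^\flat:=\lambda-\lambda^\sharp,\qquad\lambda^+:=\lambda+R^2\omega .
\]
These functions are real, and $|\lambda^\flat|\leq\lambda^+\ll1$. Our arithmetic information concerns the sequence
\[
c_m:=\sum_{\substack{a,n\in\Z,\ (a,n)=1\\ a^2+n^2=m}}\lambda^\flat(n),
\]
which vanishes unless $m\gg X/K^4$. The following crude bounds will be used several times.

\begin{lemma}\label{masslemma}
We have $\sum_n\lambda^+(n)\pc L$ and $\|\lambda^+\|^2\pc L$. For $1\leq r\leq X$ and any interval $\mathcal J$,
\begin{gather}
\sum_{r\mid n}\lambda^+(n)\pc\frac Lr+1,\qquad\sum_{n\in\mathcal J}\lambda^+(n)\pc\frac{|\mathcal J|}{B}+1,\label{mass1}\\
\sum_{n\equiv n'\,(r)}\lambda^+(n)\lambda^+(n')\pc\frac{L^2}{r}+L.\label{mass2}
\end{gather}
\end{lemma}

\begin{proof}
It is enough to treat $\omega$ and $\lambda$ separately. For \eqref{mass2} this is because the left side is a sum of squares. The bounds for $\omega$ hold since $\omega\ll K/B$ and its support has length $\ll LB$. For $\lambda$, \eqref{mass1} follows from $\rho(r)\ll\tau(r)$ and $f'\gg B/K$.

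In \eqref{mass2} we count $b,b'\in\I$ with $r\mid(b-b')(A(b+b')+A_1)$. There are $O(L)$ pairs with $b=b'$. Otherwise fix $r_1=(r,b-b')$. There are $O(L/r_1)$ choices for $b-b'$. Since $r/r_1$ divides the second factor, there are $O(Lr_1/r+1)$ choices for $b+b'$. Now sum over $r_1\mid r$.
\end{proof}

\section{Type I information}\label{typeisection}

Because the Type II range is so wide, a low level of distribution is enough.

\begin{prop}[Type I estimate]\label{typeiprop}
We have
\[
\sum_{d\leq X^{1/3}}\max_{x\leq X}\bigg|\sum_{m\leq x,\ d\mid m}c_m\bigg|\ll KR^{-1/2}LY .
\]
\end{prop}

\begin{lemma}\label{divlemma}
Uniformly for $r\geq1$ and $y>0$,
\begin{align}
\sum_{n\leq y,\ r\mid n}\lambda(n)&=\frac{\rho(r)}r\int_0^y\omega+O(\tau(r)),\label{div1}\\
\sum_{n\leq y,\ r\mid n}\lambda^\flat(n)&\ll\mathbf 1_{r>R}\frac{\tau(r)^3L}{r}+\tau(r)R^3.\label{div2}
\end{align}
\end{lemma}

\begin{proof}
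For \eqref{div1}, split $b$ into classes modulo $r$ and compare with an integral. The total variation of $\omega$ is $O(1)$ by \eqref{omega}. So for $\ord\xi\leq R$ the sum of $\omega(n)e(-\xi n)$ over $n\leq y$ with $r\mid n$ is $r^{-1}\int_0^y\omega+O(1)$ if $r\xi=0$. Otherwise it is $O(R)$, by partial summation. M\"obius inversion in \eqref{gauss} gives $\sum_{\ord\xi=d}G(\xi)=(\mu*\rho)(d)$. Hence
\[
\sum_{n\leq y,\ r\mid n}\lambda^\sharp(n)=\frac1r\bigg(\int_0^y\omega\bigg)\sum_{d\mid r,\ d\leq R}(\mu*\rho)(d)+O(R^3).
\]
The last sum equals $\rho(r)$ if $r\leq R$, and is always $\ll\tau(r)^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeiprop}]
If $(a,n)=1$ and $d\mid a^2+n^2$, then $(n,d)=1$. For such $n$ the variable $a$ lies in $\rho_0(d)\leq\tau(d)$ classes modulo $d$, where $\rho_0(d)$ is the number of square roots of $-1$ modulo $d$. Detecting $(a,n)=1$ by the M\"obius function, we get
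\[
\sum_{m\leq x,\ d\mid m}c_m=\frac{2\rho_0(d)}d\sum_{(n,d)=1}\lambda^\flat(n)\frac{\varphi(n)}n\sqrt{(x-n^2)_+}+O\bigg(X^\eps\sum_n\lambda^+(n)\bigg).
\]
The errors add up to $\pc X^{1/3}L$. In the main term we insert
\[
\mathbf 1_{(n,d)=1}\frac{\varphi(n)}n=\sum_{r\mid n}\mu(r)\frac{(r,d)}r
\]
and use \eqref{div2} with partial summation. Since $\sum_{d\leq X}\tau(d)(r,d)/d\ll\tau(r)^2\log^2X$, the total is
\[
\ll Y(\log X)^2\sum_{r\ll Y}\frac{\tau(r)^2}r\bigg(\mathbf 1_{r>R}\frac{\tau(r)^3L}r+\tau(r)R^3\bigg)\ll KR^{-1/2}LY.\qedhere
\]
\end{proof}

\section{Type II information: initial reductions}\label{typeiisection}

\begin{prop}[Type II estimate]\label{typeiiprop}
Let $M,N\geq X^{1/2+\eta}/L$ and $|\alpha(m)|,|\beta(k)|\leq1$. Then
\[
\sum_{\substack{m\sim M,\ k\sim N\\ mk\leq X}}\alpha(m)\beta(k)c_{mk}\ll K^{O(1)}R^{-1/12}LY .
\]
\end{prop}

For $L\asymp X^{1/4}$ and $MN\asymp X$ the range is $X^{1/4+\eta}\ll N\ll X^{3/4-\eta}$. No Siegel--Walfisz condition is imposed on the coefficients.

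Fix a smooth $\Phi:\R^2\to[0,1]$ which equals $1$ for $|x|\leq1$ and vanishes for $|x|\geq2$. For a finitely supported real sequence $\theta$ and $W,Q\geq1$, put
\[
T(z_1,z_2):=\sum_{w\in\Z^2}\Phi\Big(\frac wW\Big)\theta(w\cdot z_1)\theta(w\cdot z_2),
\]
\[
\E(\theta;W,Q):=\sum_{\substack{z_1,z_2\text{ primitive}\\ |z_1|^2,|z_2|^2\leq Q,\ \det(z_1,z_2)\neq0}}T(z_1,z_2)^2 .
\]
Proposition \ref{typeiiprop} will follow from the next two results. The first has nothing to do with $f$.

\begin{prop}[Amplification]\label{ampprop}
Let $\log^2X\leq K\leq P\leq N\leq M\leq X$, and let $\theta$ be a real sequence supported on finitely many positive integers. Let $\alpha_w$ be supported on $|w|^2\leq2M$, and let $\beta_z$ be supported on primitive $z$ with $|z|^2\sim N$. Suppose that
\begin{equation}\label{spread}
\sum_{w\in\Gamma}|\alpha_w|^2\leq\frac{V}{[\Z^2:\Gamma]}
\end{equation}
for $\Gamma=\Z^2$ and for every sublattice $\Gamma$ of prime index $p\sim P$. Then, with $W=K\sqrt{2MP}$ and $Q=2K^2N/P$,
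\[
\bigg|\sum_{w,z}\alpha_w\beta_z\theta(w\cdot z)\bigg|^2\ll K^{O(1)}V\|\beta\|^2\bigg(P^2\sqrt{\frac MN}\,\|\theta\|^2+\E(\theta;W,Q)^{1/2}\bigg).
\]
\end{prop}

\begin{prop}[Mean square estimate]\label{energyprop}
If $1\leq Q\leq L^{8/5}X^{-\eta}$ and $X\ll W^2Q\ll K^4X$, then
\[
\E(\lambda^\flat;W,Q)\ll K^{O(1)}R^{-1/3}L^4 .
\]
\end{prop}

Proposition \ref{energyprop} is proved in Section \ref{energysection}.

\subsection{Proof of Proposition \ref{ampprop}}

\subsubsection{Choosing the lattices}
Call a sublattice of prime index $p\sim P$ \emph{good} if it has no non-zero vector shorter than $10\sqrt P/K$. A reduced basis $v_1,v_2$ satisfies $|v_1||v_2|\leq2p/\sqrt3$. So a good lattice can be written as $g\Z^2$ with
\begin{equation}\label{gnorm}
\|g\|\leq K\sqrt P,\qquad\|g^{-1}\|=\|g\|/p\leq K/\sqrt P .
\end{equation}
Choose one such $g$ for each good lattice. Below, $g$ and $g'$ run over these $O(P^2)$ matrices.

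Let $z$ be primitive with $|z|^2\sim N$. The only lattice of index $p$ which contains $z$ is $\{v:p\mid\det(z,v)\}$. If it is not good, then $p\mid\det(z,v)$ for some $v$ with $0<|v|<10\sqrt P/K$. This determinant is non-zero, because $z$ is primitive and $|v|<|z|$. Thus at most $O(PK^{-2}\log X)$ primes $p\sim P$ fail, and the number $m(z)$ of good lattices containing $z$ satisfies $m(z)\gg P/\log X$.

\subsubsection{Application of Cauchy--Schwarz}
Define $\beta^g(v):=\beta_{gv}/m(gv)$ if $\beta_{gv}\neq0$, and $\beta^g(v):=0$ otherwise. Define $\alpha^g(u):=\alpha_w$ if $u=g^Tw$ with $w\in\Z^2$, and $\alpha^g(u):=0$ otherwise. Then
\[
S:=\sum_{w,z}\alpha_w\beta_z\theta(w\cdot z)=\sum_g\sum_{u,v}\alpha^g(u)\beta^g(v)\theta(u\cdot v).
\]
By \eqref{gnorm}, in every non-zero term $|u|\leq W$ and $v$ is primitive with $N/(K^2P)\leq|v|^2\leq Q$. Let $\Theta$ be the real matrix with entries $\Phi(u/W)^{1/2}\theta(u\cdot v)$, whose rows are indexed by $|u|\leq2W$ and whose columns are indexed by these $v$. We have $\sum_g\|\beta^g\|^2=\sum_z|\beta_z|^2/m(z)$. Therefore
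\begin{equation}\label{cs}
|S|^2\ll\frac{\|\beta\|^2\log X}{P}\sum_g\|\Theta^T\alpha^g\|^2 .
\end{equation}

\subsubsection{The singular values}
The entries of $\Theta^T\Theta$ are the numbers $T(v_1,v_2)$. The integer points on a line $u\cdot v=n$ are spaced $|v|$ apart, so
\[
T(v,v)\leq(1+4W/|v|)\|\theta\|^2\leq T_0:=7K^2P\sqrt{M/N}\,\|\theta\|^2 .
\]
Also $T(v,-v)=0$, since $\theta$ is supported on positive integers. Hence the off-diagonal part of $\Theta^T\Theta$ is a symmetric matrix whose eigenvalues $t_1\geq t_2\geq\cdots$ satisfy $\sum_jt_j^2\leq\E$, where $\E=\E(\theta;W,Q)$.

Let $\sigma_1\geq\sigma_2\geq\cdots$ be the non-zero singular values of $\Theta$, with orthonormal left singular vectors $x_j$. By the min--max principle, $\sigma_j^2\leq T_0+t_j$. Put $m_j:=\sum_g|\langle\alpha^g,x_j\rangle|^2$. These are diagonal entries, in an orthonormal basis, of the positive semidefinite matrix $\sum_g\alpha^g(\alpha^g)^*$. Comparing them with its trace and its Hilbert--Schmidt norm gives
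\[
\sum_jm_j\leq\sum_g\|\alpha^g\|^2\ll P^2V,\qquad\sum_jm_j^2\leq\sum_{g,g'}|\langle\alpha^g,\alpha^{g'}\rangle|^2 .
\]
Consequently
\begin{equation}\label{spectral}
\sum_g\|\Theta^T\alpha^g\|^2=\sum_j\sigma_j^2m_j\ll T_0P^2V+\E^{1/2}\bigg(\sum_{g,g'}|\langle\alpha^g,\alpha^{g'}\rangle|^2\bigg)^{1/2}.
\end{equation}

\subsubsection{Almost orthogonality}
Suppose that the lattices $g^T\Z^2$ and $g'^T\Z^2$ are distinct. They have prime index, so their sum is $\Z^2$. Their intersection thus has index $|\det g'|$ in the first and index $|\det g|$ in the second. By Cauchy--Schwarz and \eqref{spread} we get $|\langle\alpha^g,\alpha^{g'}\rangle|\leq V/P$.

If the lattices coincide, then $g'g^{-1}$ is an integer matrix of norm at most $K^2$. This leaves $O(K^8)$ choices of $g'$ for each $g$, and we use $|\langle\alpha^g,\alpha^{g'}\rangle|\leq V$. In total,
\[
\sum_{g,g'}|\langle\alpha^g,\alpha^{g'}\rangle|^2\ll P^4(V/P)^2+K^8P^2V^2\ll K^8P^2V^2 .
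\]
Inserting this in \eqref{spectral} and \eqref{cs} proves the proposition.\qed

\subsection{Proof that Propositions \ref{ampprop} and \ref{energyprop} imply Proposition \ref{typeiiprop}}

By symmetry and the support of $c_m$, we may assume that $N\leq M$ and $X/K^4\ll MN\leq X$. In particular $N\leq Y$. Perron's formula removes the condition $mk\leq X$ at the cost of a factor $O(\log X)$ and a negligible error.

If $\zeta=n+ia$ is primitive of norm $mk$, then $\Z[i]/(\zeta)\cong\Z/mk\Z$. So there are exactly four factorizations $\zeta=\overline wz$ with $|w|^2=m$ and $|z|^2=k$. In each of them $w,z$ are primitive and $n=w\cdot z$. Conversely, for primitive $w,z$ the product $\overline wz$ is primitive if and only if $w$ and $z$ are coprime in $\Z[i]$. Detecting this with the M\"obius function of $\Z[i]$, we see that it suffices to bound $\sum_{\delta\neq0}|S_\delta|$, where $\delta$ runs over Gaussian integers and
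\[
S_\delta:=\sum_{\substack{w,z\text{ primitive},\ \delta\mid w,\ \delta\mid z\\ |w|^2\sim M,\ |z|^2\sim N}}\alpha(|w|^2)\beta(|z|^2)\lambda^\flat(w\cdot z).
\]
Choose
\[
P:=(NL)^{1/2}X^{-1/4-\eta/4},
\]
so that $P\geq X^{\eta/4}$ and $2P^2\leq N$.

If $|\delta|^2>P$, then both coordinates of $\zeta=\overline wz$ are divisible by the integer $r=|\delta|^2$. Each $\zeta$ arises from $O(X^\eps)$ triples $(\delta,w,z)$. These terms therefore contribute
\[
\pc\sum_n\lambda^+(n)\sum_{r\mid n,\ r>P}\frac Yr\pc X^{-\eta/4}LY .
\]

Let $|\delta|^2\leq P$. A sublattice of index $\ell$ contains $O(1+M/\ell)$ primitive vectors with $|w|^2\leq2M$. For $\Gamma$ as in \eqref{spread}, the lattice $\Gamma\cap\delta\Z[i]$ has index $|\delta|^2[\Z^2:\Gamma]\leq M$, since the two indices are coprime. Hence Proposition \ref{ampprop} applies to $S_\delta$ with $V\ll M/|\delta|^2$ and $\|\beta\|^2\ll N/|\delta|^2$. The diagonal term is
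\[
P^2\sqrt{M/N}\,\|\lambda^\flat\|^2\pc P^2LY/N=X^{-\eta/2}L^2 .
\]
We have $W^2Q=4K^4MN$. Since $L^{21/10}\geq X^{1/2+2\eta}$, we also have
\[
Q=2K^2N/P\leq2K^2X^{1/2+\eta/4}L^{-1/2}\leq L^{8/5}X^{-\eta}.
\]
This inequality is the origin of the exponent $5/21$. Proposition \ref{energyprop} now gives
\[
|S_\delta|^2\ll K^{O(1)}|\delta|^{-4}R^{-1/6}XL^2 .
\]
As $\sum_{0<|\delta|^2\leq P}|\delta|^{-2}\ll\log X$, the result follows.\qed

\section{Applications of the Weil and Deligne bounds}\label{weilsection}

For an integer $d\geq1$ write $d=d_1d_2$, where $d_1$ is the product of the primes $p\nmid2AD$ which divide $d$ exactly once. We factor $q=q_1q_2$ in the same way. For $(\nu,q)=1$ and $h\in\Z^2$ put
\[
S(\nu,h;q):=\sum_{\substack{x_1,x_2\,(q)\\ f(x_2)\equiv\nu f(x_1)\,(q)}}e_q(h_1x_1+h_2x_2).
\]

\subsection{Points on curves}
Expanding the congruence in additive characters gives
\begin{equation}\label{zerofreq}
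S(\nu,0;q)=q\sum_{d\mid q}s_d(\nu),\qquad s_d(\nu):=\sum_{\ord\xi=d}G(\xi)G(-\nu\xi).
\end{equation}
Merikoski \cite{M1} observed that large $d$ can be discarded because the conic is non-singular. We need this in mean square.

\begin{lemma}\label{pointslemma}
We have
\[
\sum_{q\leq X}\frac1{q^2}\sideset{}{^*}\sum_{\nu\,(q)}\bigg|\sum_{d\mid q,\ d>R}s_d(\nu)\bigg|^2\ll R^{-1/3}\log^2X .
\]
\end{lemma}

\begin{proof}
The function $s_d(\nu)$ is multiplicative in $d$, and $s_{d_2}(\nu)\ll1$ by \eqref{gauss}. For $p\nmid2AD$ the evaluation of the quadratic Gauss sum gives
\[
s_p(\nu)=\frac1p\Big(\frac\nu p\Big)\sideset{}{^*}\sum_{t\,(p)}e_p\bigg(\frac{t(\nu-1)D}{4A}\bigg),
\]
where the division is modulo $p$. Hence $s_d(\nu)\ll(\nu-1,d_1)/d_1$, and for $d\mid q$ the sum of $|s_d(\nu)|^2$ over $\nu\,(q)$ is $\ll q\tau(d)/d_1$. By Cauchy--Schwarz in $d$, the expression in the lemma is
\[
\ll\sum_{q\leq X}\frac{\tau(q)}q\sum_{d\mid q,\ d>R}\frac{\tau(d)}{d_1}\ll\frac{\log^2X}{R^{1/3}}\sum_{d\geq1}\frac{\tau(d)^2}{d^{2/3}d_1}.
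\]
The series converges, as its Euler factors are $1+O(p^{-4/3})$.
\end{proof}

\subsection{Algebraic exponential sums}
Write $(q,h):=\gcd(q,h_1,h_2)$, and put
\[
\CC(h,h';q):=\sideset{}{^*}\sum_{\nu\,(q)}S(\nu,h;q)\overline{S(\nu,h';q)},\qquad\Xi:=(h_1h_2')^2-(h_1'h_2)^2 .
\]

\begin{lemma}\label{delignelemma}
For primes $p\nmid2AD$ we have
\[
\CC(h,h';p)\ll p^{3/2}(p,\Xi)^{1/2}(p,h)^{1/2}(p,h')^{1/2}.
\]
\end{lemma}

\begin{proof}
We work in $\FF_p$. Put $u_j=2Ax_j+A_1$ and $k=h/(2A)$. Up to a factor of modulus one which does not depend on $\nu$, the sum $S(\nu,h;p)$ equals
\[
S_h(\nu):=\sum_{u_2^2-\nu u_1^2+(\nu-1)D=0}e_p(k_1u_1+k_2u_2).
\]
Trivially $|S_h(\nu)|\leq2p$. For $\nu=1$ the curve is a pair of lines, and $S_h(1)=-1$ unless $h_1^2=h_2^2$.

Let $\nu\neq0,1$ and $h\neq0$. Detect the equation by an additive character with frequency $t$. The term $t=0$ vanishes, and evaluating the two Gauss sums gives
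\begin{equation}\label{kloost}
S_h(\nu)=\Big(\frac\nu p\Big)\sum_{t\neq0}e_p\bigg(t(\nu-1)D+\frac{k_1^2-\nu k_2^2}{4\nu t}\bigg)=\Big(\frac\nu p\Big)\Kl(r_h(\nu)),
\end{equation}
where
\[
\Kl(x):=\sum_{t\neq0}e_p\Big(t+\frac xt\Big),\qquad r_h(\nu):=\frac{D(\nu-1)(h_1^2-\nu h_2^2)}{16A^2\nu}.
\]
By the Weil bound, $|S_h(\nu)|\leq2p^{1/2}(p,h)^{1/2}$ for all $\nu\neq0,1$ and all $h$. This proves the lemma when $p\mid\Xi$.

Let $p\nmid\Xi$. Then $h,h'\neq0$, and the points $(h_1^2:h_2^2)$ and $(h_1'^2:h_2'^2)$ of $\mathbb P^1(\FF_p)$ are distinct. In particular the term $\nu=1$ is $O(p)$. It remains to show that
\begin{equation}\label{corr}
\sum_{\nu\neq0,1}\Kl(r_h(\nu))\overline{\Kl(r_{h'}(\nu))}\ll p^{3/2}.
\end{equation}

We use the following facts from \cite[Theorems 4.1.1, 7.4.3 and 11.1]{katz}. The function $-p^{-1/2}\Kl$ is the trace function of a lisse sheaf $\mathcal K$ on $\mathbb G_m$ of rank two and weight zero, with geometric monodromy group $SL_2$. Its local monodromy at $0$ is unipotent and non-trivial. At $\infty$ it is totally wild, with Swan conductor one.

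The rational function $r_h$ has degree one or two, and $p>2$. As $SL_2$ is connected, the pull-back $r_h^*\mathcal K$ is geometrically irreducible. It is ramified exactly at the zeros and poles of $r_h$. These form the set
\[
\{0,1,\infty,h_1^2/h_2^2\}\ \text{ if }h_1h_2\neq0,\qquad\{1,\infty\}\ \text{ if }h_1=0,\qquad\{0,1\}\ \text{ if }h_2=0 .
\]
This set determines $(h_1^2:h_2^2)$. So $r_h^*\mathcal K$ and $r_{h'}^*\mathcal K$ are not geometrically isomorphic, and their conductors are absolutely bounded. By Deligne's theorem \cite{deligne}, the trace functions of two geometrically irreducible, geometrically non-isomorphic sheaves of weight zero and bounded conductor have correlation sum $O(p^{1/2})$ (see the quasi-orthogonality relations in \cite{FKMS}). The $O(1)$ ramified points contribute $O(p)$ to \eqref{corr}, which is therefore proved.
\end{proof}

\begin{lemma}\label{sumoverhlemma}
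For $0<Q_1,H,J\leq X$ we have
\[
\sum_{\substack{q\leq Q_1\\ q_2\leq J}}\ \sum_{0<|h|,|h'|\leq H}|\CC(h,h';q)|\ll X^\eps J^5\big(Q_1^{5/2}H^4+Q_1^3H^2\big).
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $\CC(h,h';q)$ is a product of sums of the same kind to the moduli $q_2$ and $p\mid q_1$. In each factor $h$ and $h'$ are multiplied by a common unit. The factor modulo $q_2$ is trivially at most $q_2^5$. So Lemma \ref{delignelemma} gives
\[
\CC(h,h';q)\ll X^\eps J^5q^{3/2}(q,\Xi)^{1/2}(q,h)^{1/2}(q,h')^{1/2}.
\]
For $\Xi\neq0$ we use $(q,h)\leq(h_1,h_2)$ and $(q,h')\leq(h_1',h_2')$, together with
\[
\sum_{q\leq Q_1}(q,\Xi)\leq\tau(|\Xi|)Q_1,\qquad\sum_{0<|h|\leq H}(h_1,h_2)^{1/2}\ll H^2 .
\]
This gives the first term. The equation $\Xi=0$ says that $h_1h_2'=\pm h_1'h_2$, which has $O(X^\eps H^2)$ solutions by the divisor bound. For each of them $\sum_{q\leq Q_1}(q,h)^{1/2}(q,h')^{1/2}\ll X^\eps Q_1$, which gives the second term.
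\end{proof}

\section{Proof of Proposition \ref{energyprop}}\label{energysection}

\subsection{Reduction to congruences}
Let $Z$ be the matrix whose rows are a pair $z_1,z_2$ counted in $\E$, and put $q=|\det Z|\leq Q$. Complete $z_1$ to a basis $z_1,z_1^*$ of $\Z^2$. Then $z_2=\nu z_1\pm qz_1^*$ with $(\nu,q)=1$, and so
\[
Z\Z^2=\Gamma(q,\nu):=\{n\in\Z^2:n_2\equiv\nu n_1\,(q)\}.
\]
We say that $Z$ has \emph{type} $(q,\nu)$, with $\nu$ taken modulo $q$. Setting $F_Z(y):=\Phi(Z^{-1}y/W)$, we have
\[
T(Z):=T(z_1,z_2)=\sum_{n\in\Gamma(q,\nu)}F_Z(n)\lambda^\flat(n_1)\lambda^\flat(n_2).
\]
Many matrices can have the same type, but their weights hardly overlap.

\begin{lemma}\label{overlaplemma}
For every type $(q,\nu)$ and every real point $y\in f(\I)^2$,
\[
\sum_{Z\text{ of type }(q,\nu)}F_Z(y)\ll K^{16}.
\]
\end{lemma}

\begin{proof}
Fix one $Z$ with $F_Z(y)\neq0$, and put $w=Z^{-1}y$. Let $w^\perp$ be its rotation by a right angle. Any other such matrix is $ZU$ with $U\in GL_2(\Z)$, and it satisfies
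\[
|U^Tz_1|\leq\sqrt Q,\qquad|U^Tw^\perp|=|U^{-1}w|\leq2W .
\]
Let $\Omega$ be the matrix with columns $z_1/\sqrt Q$ and $w^\perp/W$. Then $\|\Omega\|\ll1$ and $\|U^T\Omega\|\ll1$. By \eqref{omega},
\[
|\det\Omega|=\frac{y_1}{W\sqrt Q}\gg K^{-4}.
\]
Hence $\|U\|\ll K^4$, which leaves $O(K^{16})$ possibilities for $U$.
\end{proof}

Put $J:=X^{\eta/10}$. We may assume that $R^2\leq J$. Call a modulus $q\leq Q$ \emph{exceptional} if
\[
q\leq\frac{QL}{BJ}\qquad\text{or}\qquad q_2>J,
\]
and \emph{regular} otherwise.

\subsection{The exceptional moduli}
Expand $T(Z)^2$ as a sum over $n,n'\in\Gamma(q,\nu)$ and use $|\lambda^\flat|\leq\lambda^+$. Write
\[
\Delta:=n_1n_2'-n_2n_1',\qquad r:=\gcd(n_1,n_2,n_1',n_2').
\]
In a non-zero term $n=Zw$ and $n'=Zw'$ with $w,w'\in\Z^2$ of length at most $2W$. Thus $q\mid\Delta$ and $|\Delta|\leq4W^2q$. Given $q,n,n'$, there are at most $(n_1,n_1',q)$ classes $\nu$ with $n,n'\in\Gamma(q,\nu)$. If there is at least one, this greatest common divisor equals $(r,q)$. By Lemma \ref{overlaplemma}, the exceptional moduli contribute
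\begin{equation}\label{exc}
\pc\sum_{n,n'}\lambda^+(n_1)\lambda^+(n_2)\lambda^+(n_1')\lambda^+(n_2')\sum_{\substack{q\text{ exceptional}\\ q\mid\Delta,\ |\Delta|\leq4W^2q}}(r,q).
\end{equation}
We call the product of the four factors $\lambda^+$ the weight of $(n,n')$.

If $\Delta=0$, the inner sum is at most $\tau(r)Q$. By Cauchy--Schwarz and the divisor bound, the total weight of these terms is $\ll X^\eps\|\lambda^+\|^4$. So they contribute $\pc QL^2\leq L^{18/5}$.

If $\Delta\neq0$, the inner sum is $\ll X^\eps r$. As $r\ll Y$ and $L\geq Y^{2/5}$, \eqref{mass1} gives $\sum_{r\mid m}\lambda^+(m)\pc Lr^{-2/5}$. Applying this to three of the variables, we find that the terms with $r>J^{1/6}$ contribute
\[
\pc L^3\sum_{r>J^{1/6}}r^{-1/5}\sum_{r\mid m}\lambda^+(m)\pc J^{-1/30}L^4 .
\]

For the terms with $\Delta\neq0$ and $r\leq J^{1/6}$, it suffices to show that the $(n,n')$ for which the inner sum in \eqref{exc} is non-empty have total weight $\pc J^{-1/3}L^4$.

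Suppose first that $q\leq QL/(BJ)$. Then $|\Delta|\pc XL/(BJ)$. Once the other three variables are fixed, $n_1$ lies in an interval of length $\pc LB/J$. By \eqref{mass1} the total weight is $\pc L^4/J$.

Suppose next that $q_2>J$. Up to a factor dividing $2AD$, the number $q_2$ is powerful. Hence $k^2\mid\Delta$ for some $k$ with $J^{1/3}\ll k\leq Q^{1/2}$. Fix $k,n_1',n_2'$. Sort $n_1$ and $n_2$ by the common class of $n_1n_2'$ and $n_2n_1'$ modulo $k^2$, and apply Cauchy--Schwarz and \eqref{mass2}. This gives
\[
\sum_{n_1n_2'\equiv n_2n_1'\,(k^2)}\lambda^+(n_1)\lambda^+(n_2)\pc\frac{L^2}{k^2}\big((k^2,n_1')+(k^2,n_2')\big)+L .
\]
By \eqref{mass1} we have $\sum_m\lambda^+(m)(k^2,m)\pc L+k^2$. Summing over $n_1'$, $n_2'$ and $k$, we get a total weight
\[
\pc\sum_{J^{1/3}\ll k\leq Q^{1/2}}\bigg(\frac{L^4}{k^2}+L^3\bigg)\ll J^{-1/3}L^4+L^{19/5}\ll J^{-1/3}L^4 .
\]

Altogether \eqref{exc} is $\pc J^{-1/30}L^4=X^{-\eta/300}L^4$, which is acceptable.

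\subsection{The regular moduli}
Let $q$ be regular. Then $\|Z^{-1}\|/W\leq\sqrt{2Q}/(qW)\ll J/(LB)$. So the partial derivatives of $F_Z$ of order $j$ are $\ll(J/(LB))^j$. Put
\[
I(Z):=\iint\omega(y_1)\omega(y_2)F_Z(y)\,dy .
\]
Writing $\lambda^\flat=\lambda-\lambda^\sharp$ splits $T(Z)$ into four sums.

We begin with the three sums that contain $\lambda^\sharp$. Let $F$ be smooth with $F^{(j)}\ll(J/(LB))^j$. We claim that
\begin{align}
\sum_n\lambda^\sharp(n)F(n)e(\xi n)&=\mathbf 1_{\ord\xi\leq R}\,G(\xi)\int\omega F+O(X^{-100})&&(\ord\xi\leq Q),\label{p1}\\
\sum_n\lambda(n)F(n)e(\xi n)&=G(\xi)\int\omega F+O(X^{-100})&&(\ord\xi\leq R).\label{p2}
\end{align}
For \eqref{p1}, expand $\lambda^\sharp$ and apply Poisson summation. Every non-zero frequency has size at least $1/(QR)$. Since $QRJ\leq X^{-1/20}LB$, integration by parts shows that these frequencies are negligible. For \eqref{p2}, write $n=f(b)$ and apply Poisson summation to $b$ in classes modulo $\ord\xi$. The weight $\psi(t)F(f(t))$ has $j$th derivative $\ll(J/L)^j$, so again only the zero frequency remains.

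Now detect $n\in\Gamma(q,\nu)$ by $q^{-1}\sum_{q\xi=0}e(\xi(n_2-\nu n_1))$. Sum first over a variable which carries $\lambda^\sharp$. As $\ord(\nu\xi)=\ord\xi$, \eqref{p1} leaves only the $\xi$ of order at most $R$. Then sum over the other variable by \eqref{p1} or \eqref{p2}. Each of the three sums equals
\begin{equation}\label{modelterm}
\frac{I(Z)}q\sum_{d\mid q,\ d\leq R}s_d(\nu)+O(X^{-10}).
\end{equation}

In the fourth sum we write $n_j=f(b_j)$ and put
\[
\Psi_Z(t):=\psi(t_1)\psi(t_2)F_Z(f(t_1),f(t_2)).
\]
By Poisson summation modulo $q$, this sum equals
\[
\frac1{q^2}\sum_{h\in\Z^2}S(\nu,h;q)\iint\Psi_Z(t)e_q(-h\cdot t)\,dt .
\]
By \eqref{zerofreq}, the term $h=0$ is $q^{-1}I(Z)\sum_{d\mid q}s_d(\nu)$. Let $Q_1$ be the power of two with $Q_1/2<q\leq Q_1$. The derivatives of $\Psi_Z$ of order $j$ are $\ll(J/L)^j$, so the terms with $|h|>H:=J^2Q_1/L$ are negligible. The three sums \eqref{modelterm} occur with the signs $-,-,+$. Hence
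\[
T(Z)=T_1(Z)+T_2(Z)+O(X^{-10}),
\]
where
\begin{align*}
T_1(Z)&:=\frac{I(Z)}q\sum_{d\mid q,\ d>R}s_d(\nu),\\
T_2(Z)&:=\frac1{q^2}\iint\Psi_Z(t)\sum_{0<|h|\leq H}S(\nu,h;q)e_q(-h\cdot t)\,dt .
\end{align*}

\subsubsection{Bounding the main term}
By Lemma \ref{overlaplemma}, the non-negative numbers $I(Z)$ with $Z$ of a given type have sum $\ll K^{16}L^2$. So the sum of their squares is $\ll K^{32}L^4$. By Lemma \ref{pointslemma},
\[
\sum_Z|T_1(Z)|^2\ll K^{33}R^{-1/3}L^4 .
\]

\subsubsection{Bounding the non-zero frequencies}
By Lemma \ref{overlaplemma} again,
\[
\sum_{Z\text{ of type }(q,\nu)}|T_2(Z)|\ll\frac{K^{16}}{q^2}\iint_{\I^2}\bigg|\sum_{0<|h|\leq H}S(\nu,h;q)e_q(-h\cdot t)\bigg|\,dt .
\]
We square this, apply Cauchy--Schwarz to the integral, and sum over $\nu$. Thus the modulus $q$ contributes
\[
\pc\frac{L^4}{q^4}\sum_{0<|h|,|h'|\leq H}|\CC(h,h';q)|
\]
to $\sum_Z|T_2(Z)|^2$. By Lemma \ref{sumoverhlemma}, the regular moduli with $Q_1/2<q\leq Q_1$ contribute
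\[
\pc\frac{J^5L^4}{Q_1^4}\big(Q_1^{5/2}H^4+Q_1^3H^2\big)\ll J^{13}Q^{5/2}+J^9L^2Q\ll X^{-\eta}L^4,
\]
since $Q\leq L^{8/5}X^{-\eta}$ and $J=X^{\eta/10}$. There are $O(\log X)$ values of $Q_1$. This completes the proof of Proposition \ref{energyprop}.\qed

\section{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{finalsection}

\subsection{Comparison with the model}

\begin{prop}\label{compareprop}
In the setting of Section \ref{setupsection},
\[
\sum_{\substack{a,n\in\Z\\ a^2+n^2\leq X}}\lambda^\flat(n)\Lambda(a^2+n^2)\ll K^{O(1)}R^{-1/12}LY .
\]
\end{prop}

\begin{proof}
The terms with $(a,n)>1$ come from proper prime powers and contribute $O(X^{1/2+\eps})$. It remains to bound $\sum_{m\leq X}\Lambda(m)c_m$. Let $U=X^{1/3}$. On integers larger than $U$, Vaughan's identity reads
\[
\Lambda=\mu_{\leq U}*\log-(\mu_{\leq U}*\Lambda_{\leq U})*1+\mu_{>U}*(\Lambda_{>U}*1),
\]
where the subscripts restrict the argument. Both bracketed functions are bounded by $\log X$ in absolute value.

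Proposition \ref{typeiprop} handles the first term, after partial summation. It also handles the part of the second term in which the argument $d$ of $\mu_{\leq U}*\Lambda_{\leq U}$ is at most $U$. In the rest of the second term $U<d\leq U^2$, and the other variable is $\gg X^{1/3}K^{-4}$ by the support of $c_m$. In the third term both variables exceed $U$. Since $X^{1/2+\eta}/L\leq X^{11/42}$, these sums split into $O(\log^2X)$ dyadic pieces covered by Proposition \ref{typeiiprop}.
\end{proof}

\subsection{Primes in the model}
For $n\geq1$ put
\begin{gather*}
\mathfrak s(n):=\prod_{p\nmid n}\bigg(1-\frac{\chi(p)}{p-1}\bigg),\\
\mathcal R(n):=\sum_{\substack{a\in\Z\\ a^2+n^2\leq X}}\Lambda(a^2+n^2)-2\mathfrak s(n)\sqrt{(X-n^2)_+}\,.
\end{gather*}

\begin{lemma}\label{denselemma}
Let $C'>0$.

\emph{(i) (Fouvry--Iwaniec.)} We have $\sum_{n\geq1}|\mathcal R(n)|\ll_{C'}X\log^{-C'}X$.

\emph{(ii) (Merikoski.)} If $\mathcal J\subseteq[\eta Y,(1-\eta)Y]$ is an interval of length at least $X^{9/20}$, then $\sum_{n\in\mathcal J}|\mathcal R(n)|\ll_{C'}|\mathcal J|\,Y\log^{-C'}X$.
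\end{lemma}

Part (i) is \cite[Theorem 1]{fouvryi}, with the arbitrary bounded coefficients chosen to be the signs of $\mathcal R(n)$. Part (ii) is \cite[Theorem 1.3]{M2}, with the same choice of signs $\pm1$ on $\mathcal J$. Its non-concentration hypothesis holds because $\mathcal J$ contains at most $|\mathcal J|/q+1$ multiples of any $q$.\footnote{The constant in the main term of \cite[Theorem 1.3]{M2} is the Euler product $\mathfrak s(1)$, which the arXiv version writes as $4/\pi$. We keep the product, which is also the value forced by part (i).} Only Theorem \ref{thm3} uses part (ii).

\subsection{Completion of the proofs}
Let $C>0$. Take $K=\log^{C+2}X$ and $R=K^{C_0}$, where the absolute constant $C_0\geq2$ is so large that the bound in Proposition \ref{compareprop} is $O(LY/K)$. For Theorem \ref{thm2} take $\eta=1/100$ and $\I=[B/K,2B]$. For Theorem \ref{thm3} take the given interval, and assume as we may that $\eta\leq1/100$.

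Let $\Sigma$ be the sum in the theorem. The weight $\psi(b)$ equals $1$ for all but $O(L/K)$ of the $b$ that occur in $\Sigma$. Hence
\begin{equation}\label{final}
\Sigma=\sum_n\lambda(n)\mathfrak s(n)\sqrt{(X-n^2)_+}+\frac12\sum_n\lambda(n)\mathcal R(n)+O\bigg(\frac{LY\log X}K\bigg).
\end{equation}

We have $\mathfrak s(n)=\mathfrak s(1)\sum_{r\mid n}\sigma(r)$, where $\sigma$ is multiplicative, is supported on square-free numbers, and satisfies
\[
\sigma(p)=\frac{\chi(p)}{p-1-\chi(p)},\qquad|\sigma(r)|\leq\frac{\tau(r)}r .
\]
Comparing Euler factors shows that $\mathfrak s(1)\sum_r\sigma(r)\rho(r)/r=\mathfrak S_f$. Lemma \ref{divlemma} and partial summation, used for $r\ll Y$, therefore give
\begin{align}
\sum_n\lambda(n)\mathfrak s(n)\sqrt{(X-n^2)_+}&=\mathfrak S_f\int\psi(t)\sqrt{(X-f(t)^2)_+}\,dt+O(X^\eps Y),\label{m1}\\
\sum_n\lambda^\flat(n)\mathfrak s(n)\sqrt{(X-n^2)_+}&\ll R^{-1/2}LY.\label{m2}
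\end{align}
By \eqref{m2} and Proposition \ref{compareprop} we have $\sum_n\lambda^\flat(n)\mathcal R(n)\ll LY/K$.

In both theorems $f(\I)$ has length $\asymp LB\geq X^{41/84}$. Lemma \ref{denselemma}, with $C'$ large in terms of $C$, gives
\[
\sum_n\lambda^\sharp(n)\mathcal R(n)\ll\frac{R^2K}B\sum_{n\in f(\I)}|\mathcal R(n)|\ll\frac{R^2KLY}{\log^{C'}X}\ll\frac{LY}K .
\]
Inserting these two bounds and \eqref{m1} in \eqref{final}, we obtain
\[
\Sigma=\mathfrak S_f\int_\I\sqrt{(X-f(t)^2)_+}\,dt+O(LY\log^{-C}X).
\]
This is Theorem \ref{thm3}. For $\I=[B/K,2B]$ we have $f(t)^2=A^2t^4+O(B^3)$, so the integral equals
\[
\int_0^\infty\sqrt{(X-A^2t^4)_+}\,dt+O\bigg(\frac{X^{3/4}}K+B^{5/2}\bigg)=\frac{\kappa}{\sqrt A}X^{3/4}+O\bigg(\frac{X^{3/4}}K\bigg).
\]
This proves Theorem \ref{thm2}.

Finally let $f(t)=t^2+1$. Then $\rho(p)=1+\chi(p)$, so $\mathfrak S_f$ is the product in Theorem \ref{thm1}. Proper prime powers contribute $O(X^{1/2+\eps})$ in Theorem \ref{thm2}. A prime is a sum of two squares in at most one way, up to order and signs. So it is counted at most twice, and twice only if both coordinates are values of $f$. This happens for $O(X^{1/2})$ primes, and $O(X^{1/2})$ primes arise from $b=0$. Theorem \ref{thm1} now follows by partial summation.\qed

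\begin{remark}
Proposition \ref{compareprop} allows $K$ and $R$ to be small powers of $X$. The only step above which saves no more than a power of $\log X$ is Lemma \ref{denselemma}. Suppose that for some $\delta>0$ one has $\sum_{n\leq y}e(\xi n)\mathcal R(n)\ll X^{1-\delta}$, uniformly in $y$ and for $\ord\xi\leq X^\delta$. Then partial summation bounds $\sum_n\lambda^\sharp(n)\mathcal R(n)$ by $O(R^2K^3X^{3/4-\delta})$, and Theorem \ref{thm2} holds with a power saving. We do not prove this hypothesis here.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BP} V. Blomer and A. Pascadi. Bilinear forms with Kloosterman sums via quadratic characters. arXiv:2607.24311, 2026.

\bibitem{deligne} P. Deligne. La conjecture de Weil. II. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 52:137--252, 1980.

\bibitem{DFI} W. Duke, J. Friedlander, and H. Iwaniec. Bilinear forms with Kloosterman fractions. \emph{Invent. Math.}, 128:23--43, 1997.

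\bibitem{fouvryi} \'E. Fouvry and H. Iwaniec. Gaussian primes. \emph{Acta Arith.}, 79:249--287, 1997.

\bibitem{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel, and W. Sawin. Lectures on applied $\ell$-adic cohomology. arXiv:1712.03173, 2017.

\bibitem{FI} J. Friedlander and H. Iwaniec. The polynomial $X^2+Y^4$ captures its primes. \emph{Ann. of Math. (2)}, 148:945--1040, 1998.

\bibitem{GMPP} L. Grimmelt, J. Merikoski, M. Pandey, and A. Pascadi. Primes and the M\"obius function over quadratic polynomials. arXiv:2610.41356, 2026.

\bibitem{hbli} D. R. Heath-Brown and X. Li. Prime values of $a^2+p^4$. \emph{Invent. Math.}, 208:441--499, 2017.

\bibitem{katz} N. M. Katz. \emph{Gauss sums, Kloosterman sums, and monodromy groups}. Annals of Mathematics Studies 116. Princeton University Press, 1988.

\bibitem{M1} J. Merikoski. The polynomials $X^2+(Y^2+1)^2$ and $X^2+(Y^3+Z^3)^2$ also capture their primes. arXiv:2112.03617, 2021.

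\bibitem{M2} J. Merikoski. On Gaussian primes in sparse sets. \emph{Compos. Math.}, 161:181--243, 2025. Numbering as in arXiv:2302.11331.

\bibitem{xiao} S. Y. Xiao. Prime values of $f(a,b^2)$ and $f(a,p^2)$, $f$ quadratic. arXiv:2111.04136, 2021.

\end{thebibliography}
\end{document}
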